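\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\e{\varepsilon}
\def\al{\alpha}
\def\la{\lambda}
\def\pa{\partial}
\def\vt{\vartheta}
\def\vs{\varsigma}
\def\A{\mathcal A}
\def\B{\mathcal B}
\def\T{\mathcal T}
\def\K{\mathcal K}
\def\LL{\mathcal L}
\def\PP{\mathcal P}
\def\DD{\mathcal D}
\def\fS{\mathfrak S}
\def\fW{\mathfrak W}
\def\fG{\mathfrak G}

\begin{document}

\title[Capillary waves with finite energy]{Global regularity for 2d capillary water waves\\ with finite energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global regularity for the irrotational water waves system with surface tension and no gravity, in dimension two and infinite depth, for small data $u_0\in H^5$ with $x\pa_xu_0\in L^2$. Here $u=|D|h-i|D|^{1/2}\phi$ is the variable whose $L^2$ norm measures the energy. The earlier global results, of Ifrim--Tataru and Ionescu--Pusateri, need $u_0$ and $x\pa_xu_0$ in a negative Sobolev space, and more regularity. We remove this low frequency hypothesis. In particular, the interface may be unbounded. The main step is an estimate for the linearized equation in the energy space.
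\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The capillary waves system}
Let an irrotational perfect fluid fill the region $\{y<h(t,x)\}\subset\mathbb R^2$, and let $\phi$ be the trace of its velocity potential on the surface. With unit surface tension and no gravity, the motion is governed by
\begin{equation}\label{CW}
\pa_th=G(h)\phi,\qquad
\pa_t\phi=\frac{h_{xx}}{(1+h_x^2)^{3/2}}-\frac{\phi_x^2}{2}+\frac{(G(h)\phi+h_x\phi_x)^2}{2(1+h_x^2)},
\end{equation}
where $G(h)$ is the Dirichlet--Neumann operator. Set $u:=|D|h-i|D|^{1/2}\phi$. For small slopes the conserved energy satisfies
\begin{equation}\label{energy}
\frac12\int\phi\,G(h)\phi\,dx+\int\big(\sqrt{1+h_x^2}-1\big)\,dx\approx\|u\|_{L^2}^2 .
\end{equation}
The system is invariant under $u\mapsto u(\la^{3/2}t,\la x)$, with generator $S_E:=\frac32t\pa_t+x\pa_x$.

For the local theory we refer to Ambrose--Masmoudi \cite{AM}, Alazard--Burq--Zuily \cite{ABZ} and, at low regularity, Wan \cite{Wan}. Small localized gravity waves in two dimensions were studied by Wu \cite{Wu}, and shown to be global by Ionescu--Pusateri \cite{IP1} and Alazard--Delort \cite{AD}; see also \cite{HIT,IT1}. For gravity waves the low frequency hypotheses were later relaxed by Wang \cite{Wang} and Ai--Ifrim--Tataru \cite{AIT}. In three dimensions, see \cite{GMS} for capillary waves and \cite{IPT} for gravity waves with nonlocalized data.

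Two global results are known for small data in \eqref{CW}. Ifrim and Tataru \cite{IT} work in holomorphic coordinates. They require the analogues of $u_0$ and $x\pa_xu_0$ to lie in $\dot H^{-1+s}$, for a small $s<1/8$, and they use nine derivatives of $u_0$. Ionescu and Pusateri \cite{IP} weaken the low frequency condition, and assume that
\begin{equation}\label{IPdata}
u_0\in\dot H^{-1/2+p_1}\cap\dot H^9,\qquad x\pa_xu_0\in\dot H^{-1/2+p_1}\cap\dot H^3,\qquad 0<p_1\le10^{-14}.
\end{equation}
To our knowledge this is the weakest low frequency hypothesis in the literature. It is almost half a derivative stronger than finite energy.

\subsection{The main result}
We show that finite energy is enough.

\begin{theorem}[Global regularity]\label{main}
For every $\delta>0$ there is $\bar\e>0$ with the following property. If
\begin{equation}\label{data}
\|u_0\|_{H^5}+\|x\pa_xu_0\|_{L^2}=\e_0\le\bar\e,
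\end{equation}
then \eqref{CW} has a unique global solution with $u\in C([0,\infty):H^5)$ and $u(0)=u_0$. For all $t\ge0$,
\begin{gather}
\|u\|_{H^2}+(1+t)^{-\delta}\big(\|u\|_{H^5}+\|S_Eu\|_{L^2}\big)\lesssim\e_0,\label{concl1}\\
(1+t)^{1/2}\big(\|h_{xx}\|_{W^{1,\infty}}+\|\phi_x\|_{W^{2,\infty}}+\|h_t\|_{W^{2,\infty}}\big)+(1+t)^{1/3-\delta}\|h_x\|_{L^\infty}\lesssim\e_0.\label{concl2}
\end{gather}
\end{theorem}

\begin{remark}[The class of data]
The class \eqref{data} strictly contains \eqref{IPdata}, and is larger at both low and high frequencies. For example, it includes $h_0=\e\langle x\rangle^a$, $\phi_0=\e\langle x\rangle^{-b}$ for all $a<1/2$ and $b>0$. The theorem of \cite{IP} needs $a<0$ and $b>1/2-p_1$.
\end{remark}

\begin{remark}[Decay]
The velocity and the curvature decay at the linear rate $t^{-1/2}$. For the slope, the exponent $1/3$ cannot be improved even for the linear flow, as data at frequency $t^{-2/3}$ show.
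\end{remark}

\begin{remark}[What is not proved]
Scaling suggests that $L^2$ could be replaced at low frequencies by $\dot H^s$ for any $s<1/2$. We do not reach this infinite energy range. (Self-similar solutions, which belong to the endpoint, were recently constructed in \cite{CCGGP}.) Also, Lemma \ref{flux} shows that the modulus of the profile converges as $t\to\infty$, but we do not determine its phase.
\end{remark}

\subsection{Main ideas of the proof}
The slow decay of the slope is an obstacle to the usual cubic energy estimates. We therefore use the arclength and tangent angle variables of \cite{HLS,AM}. In these variables the dispersion has constant coefficients, and the Cauchy kernel depends only on differences of the angle. As a result, the lowest frequency in each interaction carries almost half a derivative.

The main difficulty is to estimate the linearized equation in $L^2$. A perturbation at a low frequency $\mu$ transports the main wave, and the normal form which removes this interaction has size $\mu^{-1/2}$. In \cite{IP} this factor is absorbed by \eqref{IPdata}. We apply the normal forms in two stages instead. First we remove all quadratic terms except the transport. The resulting variable $v$ solves the linear equation up to a pointwise error $t^{-3/2+}$, because waves of different frequencies occupy different regions of space. The singular correction is then built on $v$, and only for $\mu\gtrsim t^{-1+}$, where it costs less than $t^{1/2}$. A reparametrization of the perturbation removes a nonlocal term caused by the arclength gauge.

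To obtain sharp decay we follow the mass of $v$ along rays. This quantity does not see the phase shifts caused by the low frequencies.

Several tools come from earlier work. Normal forms go back to Shatah \cite{Sh}. We use them in the paradifferential form of \cite{AD}, which is close to the modified energies of \cite{HIT}, together with the good unknown as in \cite{ABZ}. The use of a single scaling vector field is from \cite{IP1}, and its treatment through the linearized equation follows \cite{HIT,IT}. The splitting into hyperbolic and elliptic regions, and the analysis along rays, are inspired by \cite{AD,IT1}.

\subsection{Organization}
Section \ref{prelim} contains the notation and the bootstrap proposition. The equations are derived in Section \ref{eqs}, and the variable $v$ is studied in Section \ref{sep}. The energy estimates are in Sections \ref{EE1} and \ref{EE2}. In Section \ref{decay} we prove decay and complete the proof. The appendix treats the Dirichlet--Neumann operator.

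\section{Preliminaries}\label{prelim}

\subsection{Notation and basic lemmas}
We write $\|f\|=\|f\|_{L^2}$, and $O(\cdot)$ refers to this norm in equations between functions, unless we say otherwise. The Hilbert transform $H$ has symbol $-i\,\mathrm{sgn}\,\xi$, so $|D|=H\pa$, and $\Lambda:=|D|^{3/2}$. The numbers $\la,\mu,\nu$ are dyadic. The projections $f_\la=P_\la f$ have real even symbols supported in $\la/2\le|\xi|\le2\la$. Let
\begin{gather*}
|f|_{a,b}:=\sum_\la(\la^a+\la^b)\|f_\la\|_\infty,\qquad T_af:=\sum_\la a_{\le2^{-20}\la}f_\la,\qquad \T_a:=\tfrac12\big(T_a\pa-(T_a\pa)^*\big),\\
\Pi(f,g):=fg-T_fg-T_gf=\sum_\la f_\la\widetilde P_\la g .
\end{gather*}
For real $a$, the operator $\T_a$ is real and skew-adjoint. We use the standard estimates \cite{CM}
\begin{equation}\label{CM}
\|[m(D),a]\pa f\|+\|(a-T_a)\pa f\|+\big\||D|^{1/2}(a-T_a)|D|^{1/2}f\big\|\lesssim\|a'\|_\infty\|f\|,
\end{equation}
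where $m$ is a Mikhlin multiplier, and the bounds $\Pi:L^2\times L^2\to L^1$, $\Pi:L^\infty\times L^2\to L^2$. We denote by $E(a,f)$ any bilinear operator with symbol supported in $|\xi_1|\le2^{-10}|\xi_2|$ whose derivatives of order $j$ are $O(|\xi_2|^{-j})$. Then $\|E(a,f)\|\lesssim\|a\|_\infty\|f\|$ and
\begin{equation}\label{E}
T_a\pa-\T_a=E(a',\cdot),\qquad |D|^{-1/2}\pa T_a|D|^{1/2}-\T_a=E(a',\cdot).
\end{equation}

\subsubsection{Multilinear series}
Consider series $M=\sum_kM_k$, where $M_k$ is translation invariant and $k$-linear over $\mathbb R$. For inputs at frequencies $\vec\la=(\la_1,\dots,\la_k)$, let $\|M_k\|_{\vec\la}$ be the best constant in the inequalities $\|M_k(f_1,\dots,f_k)\|_{L^p}\le C\prod\|f_j\|_{L^{p_j}}$, where $1/p=\sum1/p_j\le1$. Let $\la_{(1)}\ge\la_{(2)}$ be the two largest frequencies and $\la_*$ the smallest. An input \emph{dominates} if its frequency exceeds $2^{100}k$ times each of the others. We define three classes. In each case the bound must hold for all $\gamma\in[0,1/2)$, with $C=C(\gamma)$:
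\begin{align*}
\fS:&\quad\|P_{\la_0}M_k\|_{\vec\la}\le C^k\min\{(\la_*/\la_0)^\gamma,(\la_0/\la_*)^{1/5}\},\\
\fW^d:&\quad\|M_k\|_{\vec\la}\le C^k\la_{(1)}^{d-\gamma}\la_*^\gamma\qquad(d=1/2,\,3/2),\\
\fG:&\quad\|M_k\|_{\vec\la}\le C^k\la_{(2)}^{3/2-\gamma}\la_*^\gamma .
\end{align*}
Clearly $|D|^d\fS\subset\fW^d$, and $|D|^{1/2}$ applied to a product of two series in $\fW^{1/2}$ is in $\fW^{3/2}$. A series in $\fW^{3/2}$ is in $\fG$ if it satisfies the $\fG$ bound when one input dominates.

The classes $\fW^d$ and $\fG$ are stable under inserting series from $\fS$ into a bounded number of slots. Indeed, the factor $(\la_*/\la_0)^\gamma$ passes the low frequency gain to the inner inputs. The sum over an intermediate frequency $\la_0$ has $O(1)$ terms if the inner series contains a dominating input. Otherwise it loses at most a logarithm of $k\la_{(2)}/\la_*$, which is absorbed by decreasing $\gamma$.

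\begin{lemma}\label{map}
Let $|U|_{0,0}$ be small and $\mathsf B=|U|_{1/3,5/2}$. Insert $W$ in one slot of $M$ and $U$ in the others.

(i) If $M=\sum_{k\ge3}M_k\in\fG$, the result is $O(\mathsf B^2\|W\|)$. If $M\in\fW^{3/2}$, the same holds for the part where $W$ does not dominate. The terms with $k\ge4$ gain a factor $|U|_{0,0}$.

(ii) If $M=\sum_{k\ge2}M_k\in\fW^{1/2}$ and $0\le s\le3/2$, the $H^{s-1/2}$ norm of the result is $\lesssim\mathsf B\|W\|_{H^s}$.
\end{lemma}

\begin{proof}
Take $\gamma=2/5$, and estimate $W$ in $L^2$ and $U$ in $L^\infty$. If $W$ dominates, its dyadic pieces give almost orthogonal outputs. In (i) the factors $\la_{(2)}^{11/10}$ and $\la_*^{2/5}$ then fall on two copies of $U$. In (ii) the factor $\la_*^{2/5}$ falls on $U$.

Suppose that $W_\nu$ does not dominate, and let $\la^\pm$ be the extreme frequencies of the copies of $U$. Then $\la_{(1)}\lesssim k\la^+$ and $\la_*^{2/5}\le\nu^{1/15}(\la^-)^{1/3}$. Summing in $\nu$ leaves $(k\la^+)^{d-1/3}(\la^-)^{1/3}$, which suffices.
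\end{proof}

Taking for $W$ the lowest or the highest input, (i) gives, for series of order at least three,
\begin{equation}\label{map2}
\|M(U)\|\lesssim\mathsf B^2\|U\|\quad(M\in\fW^{3/2}),\qquad\|\pa^5M(U)\|\lesssim\mathsf B^2\|U\|_{H^5}\quad(M\in\fG).
\end{equation}

\subsubsection{Normal forms}
A real-bilinear operator $Q(f,g)$ has four symbols, according to whether $f$ and $g$ are conjugated. Let $\la_{\min},\la_{\max}$ be the extreme values among $|\xi_1|,|\xi_2|,|\xi_1+\xi_2|$. We write $Q\in\Sigma(c)$ if the symbols satisfy $|\pa_1^i\pa_2^jq|\lesssim c\,\la_{\min}^{-i}\la_{\max}^{-j}$ when the smallest and the largest frequency are used as coordinates. The dyadic pieces of $Q$ then have kernels with $L^1$ norm $\lesssim c$.

The phases $\Omega=|\xi_1+\xi_2|^{3/2}\mp|\xi_1|^{3/2}\mp|\xi_2|^{3/2}$ satisfy $1/\Omega\in\Sigma(\la_{\min}^{-1}\la_{\max}^{-1/2})$. If one input has much higher frequency and is conjugated, then $1/\Omega\in\Sigma(\la_{\max}^{-3/2})$. Let $N=N[Q]$ have symbols $q/(i\Omega)$. Then
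\begin{equation}\label{hom}
(\pa_t-i\Lambda)N(f,g)=-Q(f,g)+N((\pa_t-i\Lambda)f,g)+N(f,(\pa_t-i\Lambda)g).
\end{equation}
We call $Q(U,g)$ \emph{admissible} if it is the sum of an element of $\Sigma(\la_{\min}^{3/2})$ and a constant multiple of $T_{H\vs}|D|\bar U$, where $\vs=-|D|^{1/2}\Im g$. In this case $N\in\Sigma((\la_{\min}/\la_{\max})^{1/2})\subset\fS$. Schur's test, applied for each dyadic piece of $U$, gives
\begin{gather}
\|Q(U,g)\|\lesssim\mathsf B\||D|^{2/5}g\|,\qquad\||D|^{-2/5}Q(U,g)\|\lesssim\mathsf B\|g\|,\label{Qb}\\
\|N(U,g)\|\lesssim\min\big\{|U|_{0,0}\|g\|,\ \mathsf B\||D|^{-2/5}g\|\big\},\qquad\||D|^{2/5}N(U,g)\|\lesssim\mathsf B\|g\|.\label{Nb}
\end{gather}

\subsubsection{Dispersive estimates}
From now on the space variable is $\al$. For $g=e^{it\Lambda}f$ at frequency $\la$ and $t\ge1$, let
\[
[g]:=\|g\|+\la\|\al f\|,\qquad I_\la:=\{\al:\ \tfrac12\le|\al|/(t\la^{1/2})\le8\}.
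\]
Note that $[g(\cdot-y)]\lesssim\langle\la y\rangle[g]$, and that $I_\la\cap I_\mu=\emptyset$ if $\mu\le2^{-10}\la$.

\begin{lemma}\label{disp}
Let $\xi=\xi(\al/t)$ solve $\Lambda'(\xi)=-\al/t$, and let $\Psi=\al\xi+t|\xi|^{3/2}$. For a constant $c\ne0$,
\begin{gather}
\|g\|_\infty\lesssim t^{-1/2}\la^{1/4}\|f\|_{L^1},\qquad\|f\|_{L^1}^2\lesssim\la^{-1}\|g\|[g],\label{KS}\\
\big|g(\al)-ct^{-1/2}e^{i\Psi}|\xi|^{1/4}\widehat f(\xi)\big|\lesssim t^{-3/5}\la^{-2/5}[g],\label{stat}\\
\la\|(|\al|+t\la^{1/2})g\|_{L^2(I_\la^c)}+\la^{1/2}\|(|\al|+t\la^{1/2})g\|_{L^\infty(I_\la^c)}\lesssim[g].\label{ell}
\end{gather}
\end{lemma}

\begin{proof}
The first two lines are Lemmas 2.2, 2.3 and 10.2(ii) of \cite{IP}. For \eqref{ell}, integrate by parts once in the Fourier integral for $g$. Outside $I_\la$, one of $|\al|$ and $t|\Lambda'|$ is at most half of the other. Expand $(\al+t\Lambda')^{-1}$ in a geometric series, and apply the Plancherel and Bernstein inequalities to each term.
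\end{proof}

\subsection{Arclength variables and the main proposition}
It is convenient to prescribe the data at $t=1$. We parametrize the surface by the arclength $\al=x+\int_{-\infty}^x(\sqrt{1+h_x^2}-1)$. Let $z(t,\al)$ be the position and write $z_\al=e^{i\theta}$. Let $\sigma=\phi_\al$ and $n$ be the tangential and normal velocities of the fluid. Then $z_t=(\rho+in)z_\al$ for a real function $\rho$. Differentiating this relation in $\al$ and using Bernoulli's law, we see that \eqref{CW} is equivalent to
\begin{equation}\label{arc}
\theta_t=n_\al+\rho\theta_\al,\qquad\phi_t=\theta_\al+\rho\sigma+\tfrac12(n^2-\sigma^2),\qquad\rho=\int_{-\infty}^\al\theta_\al n .
\end{equation}
Let $U:=\theta-i|D|^{-1/2}\sigma$ and $S:=\frac32t\pa_t+\al\pa_\al$. A solution is called \emph{smooth} if $h,\phi,S_Eh,S_E\phi$ are continuous in time with values in $H^\infty$.

\begin{proposition}[Bootstrap]\label{boot}
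Let $\delta$ be small, let $\e_0$ be small depending on $\delta$, and set $\e_1=\e_0^{3/4}$. Suppose that a smooth solution on $[1,T]$ satisfies $\|U(1)\|_{H^5}+\|SU(1)\|\lesssim\e_0$ and
\begin{equation}\label{BA}
\|U\|_{H^2}+t^{-\delta}\big(\|U\|_{H^5}+\|SU\|\big)+t^{1/2}|U|_{1/3,5/2}\le\e_1 .
\end{equation}
Then the left-hand side of \eqref{BA} is $\lesssim\e_0$.
\end{proposition}

We assume these hypotheses until Section \ref{end}. Constants may depend on $\delta$. We set
\[
\A:=\e_1t^{-3/10},\qquad\B:=\e_1t^{-1/2}.
\]
Since $\|U_\la\|_\infty\lesssim\min(\e_1\la^{1/2},\B\la^{-1/3})$, we have $|U|_{0,1}\lesssim\A$. By \eqref{energy}, $\|U\|\lesssim\e_0$.

\section{Derivation of the main equations}\label{eqs}

The next proposition is proved in Appendix \ref{DN}.

\begin{proposition}\label{propDN}
The normal velocity is a series $n=n(U)$, linear in $\sigma$, with the following properties.

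(i) The linear and quadratic parts are $H\sigma$ and $\pa[\pa^{-1}\theta,H]H\sigma$, and $|D|^{-1/2}n\in\fS$. The terms of order at least two vanish when the input $\sigma$ dominates.

(ii) The series $G:=n_\al-|D|(\sigma-T_n\theta)+T_\sigma\theta_\al$ is in $\fG$, and $\pa^{-1}G\in\fW^{1/2}$.

(iii) For a real function $\tau$, the derivative of $n$ in the direction $(\tau\theta_\al,\pa(\tau\sigma))$ equals $\pa(\tau n)-r$. Here $|D|^{-1/2}r$ is a series in $\fS$ with one input $\tau_\al$, one input $|D|^{-1/2}\sigma$, and all other inputs $\theta$. It vanishes when $\sigma$ dominates.
\end{proposition}

By (i) and Lemma \ref{map}, $\big||D|^{-1/2}n\big|_{a,b}\lesssim|U|_{a,b}$ for $0\le a\le b$, and
\begin{equation}\label{nb}
\begin{gathered}
\|n\|_{W^{2,\infty}}\lesssim\B,\qquad\|n-H\sigma\|_{W^{1,\infty}}\lesssim\A\B,\\
\|n_\al-|D|\sigma\|_{W^{1,\infty}}\lesssim\B^2,\qquad\|n-H\sigma\|_{H^1}\lesssim\e_1\B .
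\end{gathered}
\end{equation}

We separate the nonlocal part of $\rho$. Let
\[
Y(f,g):=\Pi(f,g)+\pa^{-1}(T_{f_\al}g+T_gf_\al),\qquad\text{so that}\quad Y(f,g)_\al=\Pi(f,g_\al)+f_\al g .
\]
We have $\|Y\|_{\la_1,\la_2}\lesssim\min(1,\la_1/\la_2)$, and
\[
\rho=\rho^\flat+\beta,\qquad\rho^\flat:=Y(\theta,n)\in\fW^{1/2},\qquad\beta:=-\int_{-\infty}^\al\Pi(\theta,n_\al).
\]
Note that $\|\rho_\al\|_\infty+\|\beta_\al\|_{W^{1,\infty}}\lesssim\B^2$. For $W=\vt-i|D|^{-1/2}\vs$ with $\vt,\vs$ real, let $\DD_\beta W:=\beta\vt_\al-i|D|^{-1/2}\pa(\beta\vs)$. Then \eqref{arc} reads
\begin{equation}\label{eqU}
U_t=F(U)+\DD_\beta U,\qquad F(U)=i\Lambda U+F_2(U,U)+F_{\ge3}(U),\qquad F_2,F_{\ge3}\in\fW^{3/2},
\end{equation}
where $F$ is obtained by replacing $\rho$ with $\rho^\flat$.

The quadratic terms in the equations for $\theta$ and $\phi$ are $\pa^2[\pa^{-1}\theta,H]H\sigma$ and $\frac12((H\sigma)^2-\sigma^2)$. With $\xi_0=\xi_1+\xi_2$, their symbols are
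\[
i\xi_0^2\xi_1^{-1}(\mathrm{sgn}\,\xi_0\,\mathrm{sgn}\,\xi_2-1)\qquad\text{and}\qquad-\tfrac12(1+\mathrm{sgn}\,\xi_1\,\mathrm{sgn}\,\xi_2).
\]
The first vanishes when $|\xi_2|>|\xi_1|$, and the second unless $|\xi_1|,|\xi_2|\le|\xi_0|$. Expanding in the low frequency, we find
\begin{equation}\label{F2}
F_2(U,U)=-\T_\sigma U-T_{H\sigma}|D|\bar U+Q_0(U,U),\qquad Q_0\in\Sigma(\la_{\min}^{3/2}).
\end{equation}

Let $b:=\sigma-\rho$. For $W$ as above, set $\tilde\vs:=\vs-T_n\vt$ and
\begin{align*}
\LL W&:=\big(\vt_t+T_b\vt_\al-|D|\tilde\vs\big)-i|D|^{-1/2}\big(\vs_t+\pa T_b\vs-\vt_{\al\al}-\pa T_nH\tilde\vs\big),\\
E_\beta W&:=(\beta-T_\beta)\vt_\al-i|D|^{-1/2}\pa(\beta-T_\beta)\vs .
\end{align*}
By \eqref{CM}, $E_\beta W=O(\B^2\|W\|)$.

\begin{proposition}\label{para}
We have $\LL U=R(U)+E_\beta U$, where $R\in\fG$ and the quadratic part of $R$ is in $\Sigma(\la_{\min}^{3/2})$.
\end{proposition}

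\begin{proof}
By \eqref{arc}, the real part of $\LL U$ is $G+(\rho-T_\rho)\theta_\al$. The imaginary part is $-|D|^{-1/2}\pa$ applied to
\[
(\rho-T_\rho)\sigma+T_n\pa^{-1}(G-T_\sigma\theta_\al)+\tfrac12\Pi(n,n)-\tfrac12\Pi(\sigma,\sigma).
\]
The contribution of $\beta$ is $E_\beta U$. The rest, $R$, is in $\fW^{3/2}$, and its quadratic part is as claimed by \eqref{F2} and \eqref{E}.

Suppose now that one input dominates. All the $\Pi$ terms vanish. The terms $G$ and $|D|^{1/2}T_n\pa^{-1}G$ are controlled by Proposition \ref{propDN}(ii). Regard the other terms as trilinear in $\theta$, $|D|^{-1/2}\sigma$ and $|D|^{-1/2}n$. Then $T_{\theta_\al}\rho^\flat$ and $|D|^{1/2}T_\sigma\pa^{-1}T_{\theta_\al}n$ have norm $\lesssim\la_{(2)}\la_*^{1/2}$. What remains is, up to a Hilbert transform,
\[
|D|^{1/2}\big(T_\sigma\pa^{-1}T_n-T_n\pa^{-1}T_\sigma\big)\theta_\al .
\]
Here the leading symbols cancel, which gains a factor $\la_{(2)}/\la_{(1)}$. The norm is therefore $\lesssim\la_{(2)}^{3/2}\la_*^{1/2}\la_{(1)}^{-1/2}$. Substituting the series for $n$ completes the proof.
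\end{proof}

\section{The normal form and separation estimates}\label{sep}

Let $N_0$ be the symmetrized normal form of $F_2(U,U)+\T_\sigma U$, and define
\[
v:=U+N_0(U,U).
\]
By \eqref{F2}, $N_0\in\Sigma((\la_{\min}/\la_{\max})^{1/2})$. Hence $U$ and $v$ have equivalent $H^s$ norms and $|\cdot|_{a,b}$ norms for nonnegative indices. Commuting $S$ with $N_0$ produces an operator of the same class, so $\|S(v-U)\|\lesssim\A(\|SU\|+\|U\|)$. By \eqref{hom},
\begin{equation}\label{eqv}
(\pa_t-i\Lambda)v=-\T_\sigma v+M(U)+\DD_\beta U+2N_0(U,e),
\end{equation}
where
\[
e:=F_{\ge3}+\DD_\beta U,\qquad M:=F_{\ge3}+2N_0(U,F_2)+\T_\sigma N_0(U,U)\in\fW^{3/2}.
\]
For the term $N_0(U,F_2)$ we use here that $F_2\in\Sigma(|\xi_0|\la_{\min}^{1/2})$.

Let $a=a(t):=(\sum_\la[v_\la]^2)^{1/2}$. Since $e^{it\Lambda}\al\pa\,e^{-it\Lambda}v=Sv-\frac32t(\pa_t-i\Lambda)v$, we have
\begin{equation}\label{aeq}
a\lesssim\|U\|+\|SU\|+t\|(\pa_t-i\Lambda)v\| .
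\end{equation}
Let $\sigma':=-|D|^{1/2}\Im v$. Then $\sigma-\sigma'$ is a quadratic term in $\fW^{1/2}$, and $\|\sigma-\sigma'\|\lesssim\e_1\B$. We write $c_{\ll\la}:=c_{\le2^{-15}\la}$. Using the better of Bernstein's inequality and \eqref{ell} for each $\sigma'_\mu$, we get
\begin{equation}\label{low}
\|\sigma'_{\ll\la}\|_{L^2(I_\la)}\lesssim a\,t^{-1/2}\la^{-1/4},\qquad\|\sigma'_{\ll\la}\|_{L^\infty(I_\la)}\lesssim a\,t^{-1}\la^{-1/2}\log(2+t\la^{3/2}).
\end{equation}
The function $\T_cv_\la$ is $\la$ times an average of products of translates of $c_{\ll\la}$ and $v_\la$, with a Schwartz kernel at scale $1/\la$. Such translations do not affect Lemma \ref{disp}.

\begin{lemma}\label{lemL}
We have $a\lesssim\|U\|+\|SU\|+\e_1^2\lesssim\e_1t^\delta$, and
\begin{equation}\label{beta}
\|\beta\|_{W^{2,\infty}}\lesssim\e_1^2t^{-1+\delta},\qquad\|\T_\sigma v_\la\|\lesssim\e_1^2t^{-1+\delta}\min(\la,\la^{-1})^{1/6}.
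\end{equation}
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{Tv}
\|\T_\sigma v_\la\|\lesssim\e_1(a+\e_1)t^{-1}\min(\la,\la^{-1})^{1/6}.
\end{equation}
If $\la\le t^{-3/5}$, the trivial bound $\la\B\e_1$ suffices. Otherwise, $\sigma-\sigma'$ contributes $\e_1\B\la\|v_\la\|_\infty$. The function $\sigma'$ contributes $at^{-1/2}\la^{3/4}\|v_\la\|_\infty$ in $I_\la$, by \eqref{low}, and $\B at^{-1}\la^{-1/2}$ outside $I_\la$, by \eqref{ell}. This proves \eqref{Tv}. With \eqref{eqv} and \eqref{map2}, we obtain
\begin{equation}\label{loop1}
t\|(\pa_t-i\Lambda)v\|\lesssim\e_1\big(a+\e_1+t\|\beta\|_\infty\big).
\end{equation}

Next we estimate $\beta$. We have $n_\al=\theta_t-\rho\theta_\al$ and $\frac32t\theta_t=S\theta-\al\theta_\al$. Also $2\Pi(\theta,\al\theta_\al)=\al\pa\Pi(\theta,\theta)$ plus a term with $L^1$ norm $\lesssim\e_1^2$, and $\|\rho\theta_\al\|\lesssim\e_1(\B^2+\|\beta\|_\infty)$. Integrating, we get
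\[
t\|\beta\|_\infty\lesssim\e_1\|SU\|+\e_1^2+\e_1^2t\|\beta\|_\infty+\sup_\al|\al|\sum_\la|U_\la|^2 .
\]
We have $|\al||v_\la|^2\lesssim\|v_\la\|[v_\la]$. In $I_\la$ this is \eqref{KS}, and outside it is the product of \eqref{ell} and Bernstein's inequality. So $v$ contributes $\e_1a$ to the last term.

For $g=N_0(U,U)$ we use $|\al||g_\la|^2\le\|g_\la\|^2+2\|g_\la\|\|\al\pa g_\la\|$ and $\al\pa g=Sg-3tN_0(U,U_t)$. Write $U_t=i\Lambda U+(U_t-i\Lambda U)$. The symbol bounds give
\begin{gather*}
\||D|^{2/5}g\|+\||D|^{-2/5}N_0(U,i\Lambda U)\|\lesssim\e_1\B,\qquad\|g\|\lesssim\e_1\A,\\
\|N_0(U,U_t-i\Lambda U)\|\lesssim\e_1\A(\B+\|\beta\|_\infty).
\end{gather*}
By Cauchy--Schwarz in $\la$, the contribution of $g$ is $\lesssim\e_1\|SU\|+\e_1^2+\e_1^2t\|\beta\|_\infty$. Therefore $t\|\beta\|_\infty\lesssim\e_1(\|SU\|+a+\e_1)$. Together with \eqref{aeq}, \eqref{Tv} and \eqref{loop1}, this proves the lemma.
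\end{proof}

In particular, $\|b\|_{W^{1,\infty}}\lesssim\B$ and $\|\rho\|_{W^{1,\infty}}\lesssim\e_1t^{-3/4}$. By \eqref{KS},
\begin{equation}\label{KSv}
\|v_\la\|_\infty\lesssim\e_1\min\big(\la^{1/2},t^{-1/2+\delta/2}\la^{-1/4}\big),
\end{equation}
and hence
\begin{equation}\label{quarter}
|U|_{\gamma/2,5/2}\lesssim\e_1t^{-1/2+2\delta/3}\qquad\text{for }\gamma=\tfrac12-\tfrac{\delta}{10}.
\end{equation}
Define $w(\la):=\la^{1/4}+\la^{1/2}\log(2+\la)$ and $\|g\|_*:=\sum_\la w(\la)\|g_\la\|_{L^2+L^\infty}$.

\begin{lemma}\label{lemsep}
For $c\in\{\sigma,b\}$ and $Z\in\{\theta_\al,\theta_{\al\al},n_\al\}$ we have
\begin{gather}
|U_t-i\Lambda U|_{0,1}+\big||D|^{-1/2}(n_t-|D|\theta_\al)\big|_{0,0}\lesssim\B^2,\label{dt}\\
\sum_\la\la w(\la)\sup_y\langle\la y\rangle^{-1}\|c_{\ll\la}\,v_\la(\cdot-y)\|_{L^2+L^\infty}+\|(\pa_t-i\Lambda)v\|_*\lesssim\e_1^2t^{-3/2+3\delta/2},\label{sep1}\\
\sum_{\la\ge t^{-3/4}}\|\theta_\la Z\|_\infty\lesssim\B^2.\label{sep2}
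\end{gather}
\end{lemma}

\begin{proof}
\emph{Proof of \eqref{dt}.} The symbol bound for $F_2$ gives $|F_2|_{0,1}\lesssim\B^2$. By \eqref{beta} and $F_{\ge3}\in\fW^{3/2}$, we have $\sum_{\la\ge1}\la\|e_\la\|_\infty\lesssim\e_1^3t^{-5/4}$, and $\|e_\la\|_\infty\lesssim\e_1^3\min(t^{-5/4},\la^{1/2})$ for $\la\le1$. Thus $|e|_{0,1}\lesssim\e_1^3t^{-6/5}$, which gives the first bound.

Now differentiate the series $|D|^{-1/2}n$ in time. Its linear part, applied to $i\Lambda U$, gives $|D|^{1/2}\theta_\al$. The terms containing $U_t-i\Lambda U$ are controlled by the first bound. In the nonlinear terms containing $\Lambda U_\la$, either this input dominates and the $\fS$ bound moves $2/5$ of a derivative to another input, or $\la^{3/2}$ can be shared with an input of frequency $\gtrsim\la/k$. Both cases contribute $\B^2$.

\emph{Proof of \eqref{sep1}.} By \eqref{quarter} and \eqref{beta}, $\|c-\sigma'\|_\infty\lesssim\e_1^2t^{-1+4\delta/3}$. Also $\sum\la w(\la)\|v_\la\|_\infty\lesssim\B$. So we may replace $c$ by $\sigma'$. In $I_\la$ we use the second bound in \eqref{low}. Outside $I_\la$ we use $\|\sigma'\|_\infty\lesssim\B$, together with
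\[
\|v_\la\|_{L^\infty(I_\la^c)}\lesssim at^{-1}\la^{-1}\quad(\la\le1),\qquad\|v_\la\|_{L^2(I_\la^c)}\lesssim\e_1t^\delta\min(t^{-1}\la^{-3/2},\la^{-5})\quad(\la\ge1).
\]
This bounds the sum in \eqref{sep1}, and hence $\|\T_\sigma v\|_*$. In $M(U)$ we share $\la_*^\gamma$ between the two lowest inputs, which gives $\|M(U)\|_*\lesssim\B|U|_{\gamma/2,5/2}^2$. Finally, $\|\DD_\beta U\|_*\lesssim\B\|\beta\|_{W^{2,\infty}}$ and $\|N_0(U,e)\|_*\lesssim\A|e|_{0,1}$.

\emph{Proof of \eqref{sep2}.} We may replace $\theta$ and $Z$ by the corresponding linear expressions in $v$, with errors $\A^2\B$ and $\A\B^2$. It remains to sum $(\nu+\nu^2)\|v_\la v_\nu\|_\infty$, where a bounded smooth multiplier may act on $v_\nu$. The terms with $\nu\le2^{10}\la$ contribute $\B^2$. Let $\nu>2^{10}\la$. In $I_\nu$, \eqref{ell} gives $\sum_\la|v_\la|\lesssim at^{-5/8}\nu^{-1/2}$, so this region contributes $at^{-5/8}\B$. Outside $I_\nu$,
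\[
(\nu+\nu^2)|v_\nu|\lesssim\e_1t^\delta(1+\nu)\min(t^{-1},\nu^{-7/2}).
\]
This sums to $\e_1t^{-5/7+\delta}$, and it is multiplied by $\A$. Since $5/7+3/10>1$, we are done.
\end{proof}

\section{Energy estimates I: high Sobolev norms}\label{EE1}

Let $\PP:=\pa_t+\T_b-i\Lambda$. Since $\T_b-i\Lambda$ is skew-adjoint, $\frac d{dt}\|W\|\le\|\PP W\|$. The following lemma reduces $\LL$ to $\PP$.

\begin{lemma}\label{lin}
Suppose that $\LL W=Q(U,W)+g_1+g_2$, with $Q$ admissible. Then there is $W'$ such that $\|W'-W\|\lesssim\A\|W\|$, $\||D|^{2/5}(W'-W)\|\lesssim\B\|W\|$, and
\[
\PP W'=g_2+O\big(\B^2\|W\|+\|g_1\|+\B\||D|^{-2/5}g_2\|\big).
\]
\end{lemma}

\begin{proof}
Let $\widetilde W:=\vt-i|D|^{-1/2}\tilde\vs=W+JW$, where $JW=i|D|^{-1/2}T_n\Re W$. The operator $J$ satisfies the bounds \eqref{Nb}. If $\LL W=f_1-i|D|^{-1/2}f_2$, then $\vt_t+T_b\vt_\al-|D|\tilde\vs=f_1$ and
\[
\tilde\vs_t+\pa T_b\tilde\vs-\vt_{\al\al}=f_2-T_nf_1+T_{n_\al}H\tilde\vs-T_{n_t}\vt+(T_nT_b\pa-\pa T_bT_n)\vt .
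\]
After applying $|D|^{-1/2}$, the last term is $O(\B^2\|W\|)$. At frequencies $\le1$ this is immediate. At frequencies $\ge1$ it follows from the symbolic calculus with Lipschitz symbols \cite{Me}.

We use \eqref{E} to replace both transport operators by $\T_b$. Then, by \eqref{nb} and \eqref{dt}, we replace $b_\al$, $n_\al$, $n_t$ by $\sigma_\al$, $|D|\sigma$, $|D|\theta_\al$, with errors $O(\B^2\|W\|)$. The resulting bilinear terms are in $\Sigma(\la_{\min}^{3/2})$. By \eqref{Qb} and \eqref{Nb}, the terms $JQ(U,W)$ and $Q(U,JW)$ are $O(\B^2\|W\|)$. Therefore
\[
\PP\widetilde W=\widetilde Q(U,\widetilde W)+g,\qquad g=(1+J)(g_1+g_2)+O(\B^2\|W\|),
\]
with $\widetilde Q$ admissible. Let $N=N[\widetilde Q]$ and $W':=\widetilde W+N(U,\widetilde W)$. By \eqref{hom},
\[
\PP W'=g+N\big(U,g+\widetilde Q(U,\widetilde W)\big)+N(U_t-i\Lambda U,\widetilde W)+[\T_b,N(U,\cdot)]\widetilde W .
\]
The second and third terms are handled by \eqref{Qb}, \eqref{Nb} and \eqref{dt}.

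For the commutator, write $N(U,\cdot)=N'+N''$. Here $N'$ is the part where the second input has frequency $\ge1$ and much larger than that of $U$. This is a paradifferential operator of order $-1/2$, possibly composed with conjugation, whose symbol has Lipschitz norm $\lesssim\B$. Its commutator with $\T_b$ has norm $\lesssim\B^2$, again by \cite{Me}. The operators $\pa N''$ and $N''\pa$ have norm $\lesssim\B$ on $L^2$, so $\T_bN''$ and $N''\T_b$ have norm $\lesssim\B^2$.
\end{proof}

\begin{proposition}\label{high}
We have $\|U\|_{H^5}\lesssim\e_0t^\delta$.
\end{proposition}

\begin{proof}
Let $W=\pa^5U$. By Proposition \ref{para}, $\LL W=\pa^5R(U)+\pa^5E_\beta U+[\LL,\pa^5]U$.

In the quadratic part of $\pa^5R$ we express the higher frequency input in terms of $W$. This gives an admissible term. The rest of $\pa^5R$ is $O(\B^2\|U\|_{H^5})$ by \eqref{map2}. In $E_\beta U$ the frequency of $\beta$ is at least comparable to that of $U$, so $\|\pa^5E_\beta U\|\lesssim\B\|\beta_\al\|_{H^5}\lesssim\B^2\|U\|_{H^5}$.

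By the Leibniz rule, $[\LL,\pa^5]U$ consists of terms $E(b_\al,\cdot)$ and $E(n_\al,\cdot)$ acting on $\Re W$ and $\Im W$, and of terms with two factors $n$, one of them differentiated. The latter are $O(\B^2\|W\|)$. In the former we replace $b_\al,n_\al$ by $\sigma_\al,|D|\sigma$, and obtain admissible terms.

Lemma \ref{lin} now gives $\frac d{dt}\|W'\|\lesssim\B^2\|U\|_{H^5}\lesssim\e_1^3t^{-1+\delta}$, which suffices.
\end{proof}

\section{Energy estimates II: the linearized equation}\label{EE2}

We use the symbol $\sharp$ for first variations of \eqref{arc} at fixed $(t,\al)$. The variation generated by scaling is $U^\sharp=SU$.

\begin{proposition}\label{linearized}
Every smooth solution of the linearization of \eqref{arc} satisfies
\[
\|U^\sharp(t)\|\lesssim t^{3\delta/4}\|U^\sharp(1)\|.
\]
In particular, $\|SU\|\lesssim\e_0t^\delta$.
\end{proposition}

\subsection{Change of gauge}
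The variation $\beta^\sharp$ need not decay, so we first reparametrize. Fix a smooth $\psi$ with $\psi=0$ on $[0,1]$ and $\psi=1$ on $[2,\infty)$, and let $\Pi^t(f,g):=\sum_\la\psi(t^{3/4}\la)f_\la\widetilde P_\la g$. Define $\tau$ by
\[
\tau=\int_{-\infty}^\al m,\qquad m=\Pi^t(\theta,\vt),\qquad\vt=\theta^\sharp+\tau\theta_\al .
\]
This linear equation is solved by contraction in $L^\infty$, since $\|\theta\|\|\theta_\al\|\le\e_1^2$. Let
\[
\varphi:=\phi^\sharp+\tau\sigma,\qquad\vs:=\varphi_\al,\qquad\dot n:=n^\sharp+\tau n_\al,\qquad W:=\vt-i|D|^{-1/2}\vs .
\]
From the definition of $m$ and \eqref{sep2}, for $Z$ as in Lemma \ref{lemsep},
\begin{equation}\label{mb}
\begin{gathered}
\|\tau\|_\infty\lesssim\e_1\|W\|,\qquad\|m\|_{H^1}\lesssim\A\|W\|,\\
\|m_\nu\|\lesssim\min(\nu^{-1/3},\nu^{-5/2})\B\|W\|,\qquad\|mZ\|\lesssim\B^2\|W\|.
\end{gathered}
\end{equation}
In particular $\|m_\al\|\lesssim\B\|W\|$. Since $\|U\|_{H^2}\le\e_1$, we also have $\|W\|\approx\|U^\sharp\|$. Set $\zeta:=\rho^\sharp+\tau_t+\tau\rho_\al-\rho m$. A direct computation from \eqref{arc} gives
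\begin{align}
\vt_t&=\dot n_\al+\rho\vt_\al+\zeta\theta_\al-mn_\al,\label{l1}\\
\varphi_t&=\vt_\al+\rho\vs+\zeta\sigma+n\dot n-\sigma\vs+m(\sigma^2-\theta_\al),\label{l2}\\
\zeta_\al&=m_t-(\rho m)_\al+\vt_\al n+\theta_\al\dot n.\label{l3}
\end{align}

\begin{lemma}\label{gauge}
We have $W_t=DF(U)W+\DD_\beta W+O(\e_1t^{-1}\|W\|)$. Moreover,
\begin{equation}\label{ndot}
\|\dot n-H\vs\|_{H^{-1/2}}\lesssim\B\|W\|,\qquad\|\zeta\sigma\|\lesssim\e_1t^{-1}\|W\| .
\end{equation}
\end{lemma}

\begin{proof}
By Proposition \ref{propDN}(iii), $\dot n=Dn(U)W+\mathsf r$ with $\mathsf r=r-mn$. We claim that
\begin{equation}\label{rb}
\|\mathsf r\|\lesssim\A\B\|W\|,\qquad\|\mathsf r_\al\|\lesssim\B^2\|W\| .
\end{equation}
For $mn$ this follows from \eqref{mb}. Lemma \ref{map}(ii) gives $\|r\|\lesssim\B\|m\|_{H^1}$. In the series $r_\al\in\fW^{3/2}$, the terms where $m_\nu$ has frequency $\nu\ge2^{-100}k^{-1}\la_{(1)}$ contribute $\B\sum_\nu\nu^{7/6}\|m_\nu\|\lesssim\B^2\|W\|$. The other terms have order at least three, since $\sigma$ cannot dominate, and Lemma \ref{map}(i) applies to them. This proves \eqref{rb}. With Lemma \ref{map}(ii), it gives the first bound in \eqref{ndot}.

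Write $\zeta=Y(\vt,n)+Y(\theta,\dot n)+\zeta'$. By the dyadic bound for $Y$, the first two terms are $O(\B\|W\|)$. We compute $m_t$ from \eqref{arc} and \eqref{l1}. Then \eqref{l3} becomes
\begin{align*}
\zeta'_\al={}&\big[\Pi^t(\rho\theta_\al,\vt)+\Pi^t(\theta,\rho\vt_\al)-(\rho m)_\al\big]+\Pi^t(\theta,\zeta\theta_\al-mn_\al)\\
&+\big[(\Pi^t-\Pi)(n_\al,\vt)+(\Pi^t-\Pi)(\theta,\dot n_\al)+(\pa_t\Pi^t)(\theta,\vt)\big].
\end{align*}
We estimate this in $L^1$. The first bracket equals
\[
\sum_\la\psi(t^{3/4}\la)\big([P_\la,\rho]\theta_\al\cdot\widetilde P_\la\vt+\theta_\la\cdot[\widetilde P_\la,\rho]\vt_\al\big)-\rho_\al m .
\]
Applying \eqref{CM} with random signs gives $\sum_\la\|[P_\la,\rho]\pa f\|^2\lesssim\|\rho_\al\|_\infty^2\|f\|^2$. So this bracket contributes $\e_1\B^2\|W\|$. The middle term contributes $\e_1\B^2\|W\|+\e_1^2\|\zeta'\|_\infty$, by \eqref{mb}. The last bracket involves only frequencies $\lesssim t^{-3/4}$. There $n_\al$ and $\dot n_\al$ have $L^2$ norms $\lesssim\e_1t^{-9/8}$ and $t^{-9/8}\|W\|$, by \eqref{nb} and \eqref{ndot}. So it contributes $\e_1t^{-1}\|W\|$. Since $\zeta'$ vanishes at $-\infty$, we conclude that
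\[
\|\zeta'\|_\infty\lesssim\e_1t^{-1}\|W\|,\qquad\|\zeta'_\al\|\lesssim\e_1t^{-1/2}\|W\| .
\]
For the second bound, the first line of the formula for $\zeta'_\al$ is $O(\A\|\rho\|_{W^{1,\infty}}\|W\|+\A\|\zeta\theta_\al-mn_\al\|)$, and Bernstein's inequality applies to the second line. The second bound in \eqref{ndot} follows.

Finally, let $\zeta'':=\zeta'+Y(\theta,\mathsf r)$. By \eqref{l1} and \eqref{l2}, the error in the lemma is $f_1-i|D|^{-1/2}\pa f_2$, where
\[
f_1=\mathsf r_\al-mn_\al+\zeta''\theta_\al,\qquad f_2=n\mathsf r+\zeta''\sigma+m(\sigma^2-\theta_\al).
\]
We have $\|Y(\theta,\mathsf r)\|_{H^1}\lesssim\A\|\mathsf r\|_{H^1}$. With \eqref{mb}, \eqref{rb} and the bounds for $\zeta'$, this gives $\|f_1\|+\|f_2\|_{H^1}\lesssim\e_1t^{-1}\|W\|$.
\end{proof}

\subsection{Reduction to the transport term}
The proof of Proposition \ref{para}, with $\rho^\flat$ in place of $\rho$, is an identity for the series $F$. We differentiate it in the direction $W$. The derivative of $R$ is an admissible term plus $O(\B^2\|W\|)$, by Lemma \ref{map}(i).

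The derivative also falls on the coefficients $\sigma-\rho^\flat$ and $n$. By Lemma \ref{map}(ii), their variations are $\vs$ and $H\vs$, up to errors of size $\B\|W\|$ in $H^{-1/2}$. They occur as low frequency factors against $U$, which carries one derivative, or half a derivative and a factor $n$. So all the terms of order at least three are $O(\B^2\|W\|)$. The bilinear terms are $-\T_\vs U-T_{H\vs}|D|\bar U$ modulo $\Sigma(\la_{\min}^{3/2})$. By Lemma \ref{gauge},
\[
\LL W=Q(U,W)-\T_\vs U+O(\e_1t^{-1}\|W\|),\qquad Q\text{ admissible}.
\]
We apply Lemma \ref{lin} with $g_2=-\T_\vs U$, noting that $\||D|^{-2/5}g_2\|\lesssim\B\|W\|$. Let $\vs':=-|D|^{1/2}\Im W'$. We have $|U-v|_{3/2,3/2}\lesssim\B^2$ and $\||D|^{2/5}(W'-W)\|\lesssim\B\|W\|$. Hence we may replace $U$ and $\vs$ by $v$ and $\vs'$, and obtain
\begin{equation}\label{reduced}
\PP W'=-\T_{\vs'}v+O(\e_1t^{-1}\|W\|).
\end{equation}

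\subsection{Very low frequencies}
Let $\ell(t)$ be the $L^2$ norm of the part of $\Im W'(t)$ at frequencies $|\xi|\le4t^{-3/4}$. We claim that
\begin{equation}\label{vlow}
\ell(t)\lesssim\|W(1)\|+t^{-1/8}\sup_{s\le t}\|W(s)\| .
\end{equation}
By \eqref{l2}, \eqref{nb}, \eqref{mb} and \eqref{ndot}, at time $s$ the function $\varphi_t-\vt_\al-(H\sigma H\vs-\sigma\vs)$ has $H^{-1/2}$ norm $\lesssim s^{-3/4}\|W\|$. The part of $H\sigma H\vs-\sigma\vs$ at frequencies $\le\mu$ involves only inputs at frequencies $\le\mu$. So, for $\mu\lesssim1$,
\[
\frac d{ds}\|1_{|D|\le\mu}\Im W(s)\|\lesssim\big(\mu^{3/2}+\mu s^{-1/2}+\mu^{1/2}s^{-3/4}\big)\|W(s)\| .
\]
Take $\mu=4t^{-3/4}$ and integrate over $[1,t]$. Since $\|W'-W\|\lesssim\A\|W\|$, we get \eqref{vlow}.

\subsection{The singular normal form}
Let $N_1$ be the normal form of the bilinear operator $(W',g)\mapsto-\T_{\vs'}g$. Its phases are $\Omega_0\mp|\xi_1|^{3/2}$, where $\Omega_0=|\xi_1+\xi_2|^{3/2}-|\xi_2|^{3/2}$. For inputs at frequencies $\mu\ll\la$, replacing both phases by $\Omega_0$ changes the symbols by a relative error $(\mu/\la)^{1/2}$. Therefore $N_1$ is the sum of an operator in $\Sigma((\la/\mu)^{1/2})$ acting on $\Im W'_\mu$ and an operator in $\Sigma(1)$ acting on $W'_\mu$.

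Let $\mu_0:=t^{-1+3\delta/2}$, and let $P_>$ be a smooth cutoff to $|\xi|\gtrsim\mu_0$, with $P_>=1$ for $|\xi|\ge2\mu_0$. Define
\[
\Xi:=N_1(P_>W',v),\qquad W'':=W'+\Xi .
\]
We have $\|\Xi\|\lesssim\mu_0^{-1/2}\B\|W\|\le\e_1\|W\|$, so $\|W''\|\approx\|W\|$. By \eqref{hom} and \eqref{reduced},
\begin{align*}
\PP W''={}&-\T_{(1-P_>)\vs'}v+N_1\big((\pa_t-i\Lambda)P_>W',v\big)\\
&+N_1\big(P_>W',(\pa_t-i\Lambda)v\big)+\T_b\Xi+O(\e_1t^{-1}\|W\|).
\end{align*}
The first term is $O(\mu_0^{1/2}\B\ell)=O(\e_1t^{-1+3\delta/4}\ell)$.

For the second term, \eqref{reduced} gives $\|P_\mu(\pa_t-i\Lambda)W'\|\lesssim(\mu\B+\e_1t^{-1})\|W\|$. The time derivative of $P_>$ is a multiplier of size $t^{-1}$. Summing over $\mu_0\lesssim\mu\ll\la$, this term is
\[
O\big((\B^2+\mu_0^{-1/2}\B t^{-1})\|W\|\big)=O(\e_1t^{-1}\|W\|).
\]

In the last two terms we estimate $W'_\mu$ in $L^2\cap L^\infty$. By Bernstein's inequality and the structure of $N_1$, the sum over $\mu$ is bounded by
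\[
\sum_{\mu_0\lesssim\mu\ll\la}\Big((\la/\mu)^{1/2}\|\Im W'_\mu\|_{L^2\cap L^\infty}+\|W'_\mu\|_{L^2\cap L^\infty}\Big)\lesssim w(\la)\big(\mu_0^{-1/2}\ell+t^{3/8}\|W\|\big).
\]
The remaining factor is $(\pa_t-i\Lambda)v_\la$ in the third term. In $\T_b\Xi$ it is $\la\,b_{\ll\la}v_\la(\cdot-y)$, averaged in $y$ at scale $1/\la$. Both are controlled by \eqref{sep1}. These two terms are therefore $O(\e_1^2t^{-1+3\delta/4}\ell+\e_1^2t^{-1}\|W\|)$.

Altogether, using \eqref{vlow},
\[
\frac d{dt}\|W''\|\lesssim\e_1t^{-1}\sup_{s\le t}\|W(s)\|+\e_1t^{-1+3\delta/4}\|W(1)\| .
\]
Since $\e_1\ll\delta$, Proposition \ref{linearized} follows from Gronwall's inequality.\qed

\section{Decay estimates}\label{decay}

Let $f:=e^{-it\Lambda}v$ be the profile. By Propositions \ref{high} and \ref{linearized} and Lemma \ref{lemL}, we now know that $\|v\|\lesssim\e_0$ and $\|v\|_{H^5}+a\lesssim\e_0t^\delta$. Hence \eqref{KS} gives
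\begin{equation}\label{Zweak}
\|\widehat{f_\la}\|_\infty+t^{1/2}\la^{-1/4}\|v_\la\|_\infty\lesssim\e_0t^\delta\la^{-1/2}\langle\la\rangle^{-5/2}.
\end{equation}
We have to remove the factor $t^\delta$. Let $\eta$ be a small absolute constant, and assume $\delta\ll\eta$.

\subsection{The mass along rays}

\begin{lemma}\label{flux}
If $1\le t_0\le t\le\min(2t_0,T)$ and $t_0^{-100\delta}\le|\xi_0|\le t_0^{100\delta}$, then
\[
\big||\widehat f(t,\xi_0)|^2-|\widehat f(t_0,\xi_0)|^2\big|\lesssim\e_0^2t_0^{-\eta/300}.
\]
\end{lemma}

\begin{proof}
By \eqref{Zweak}, we may assume that $t_0$ is large. Let $P$ be the sum of the $P_\la$ with $t_0^{-\eta}\le\la\le t_0^\eta$. Set $g:=Pv$ and $d:=t_0^{-\eta/100}$. Fix a real $\chi_0\in C_c^\infty$ with integral one, and define
\[
\chi:=\chi_0\Big(\frac{\al/t+\Lambda'(\xi_0)}{d}\Big),\qquad\mathcal M(t):=\frac1d\int\chi|g|^2\,d\al .
\]
Near the support of $\chi$, \eqref{stat} gives
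\begin{equation}\label{wave}
\big|g-t^{-1/2}\Gamma e^{i\Psi}\big|\lesssim\e_0t^{-3/5+\eta},\qquad\Gamma:=c|\xi|^{1/4}\widehat f(t,\xi),\qquad\xi=\xi(\al/t)=\Psi_\al .
\end{equation}
Since $\|\xi\pa_\xi\widehat f\|\lesssim\e_0t^\delta$, the $C^{1/2}$ norm of $\Gamma$ as a function of $\al/t$ is $\lesssim\e_0t^{C\delta}$ there. Thus $\mathcal M$ differs from $|c|^2|\xi_0|^{1/2}|\widehat f(t,\xi_0)|^2$ by at most $C\e_0^2t^{C\delta}d^{1/2}$. It suffices to show that
\begin{equation}\label{Mprime}
|\mathcal M'(t)|\lesssim\e_0^2t^{-1-\eta/100}.
\end{equation}

\emph{Step 1: the equation for $g$.} Call a function \emph{negligible} if it is $O(\e_0t^{-1-\eta/20})$. Negligible terms in $g_t$ are compatible with \eqref{Mprime}. Let $\beta_1:=P_{\le t_0^{-\eta/10}}\beta$ and $\beta_2:=\beta-\beta_1$. Let $\mathcal C$ be the cubic part of $M(U)+\DD_{\beta_2}U$. We claim that, up to negligible terms,
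\begin{equation}\label{eqg}
(\pa_t-i\Lambda)g=-\T_\sigma g+\beta_1g_\al+P\mathcal C(g,g,g).
\end{equation}
We go through the terms of \eqref{eqv}.

The commutator $[P,\T_\sigma]v$ involves only frequencies $\approx t_0^{\pm\eta}$, so it is negligible by \eqref{beta}. The terms of order at least four, and those containing $U-v$, gain a factor $\A$. In the cubic part of $M$, suppose that one input is $(1-P)v$. If its frequency is low, we gain $t^{-0.09\eta}$ by taking $\gamma=0.49$ instead of $2/5$ in the proof of Lemma \ref{map}. If it is high, we gain $t^{-\eta}$, since that proof uses only $7/6$ derivatives.

Next, $\|\pa\beta_1\|_\infty\lesssim\e_1^2t^{-1+\delta-\eta/10}$. By \eqref{CM} and \eqref{E}, $P\DD_{\beta_1}U-\beta_1g_\al$ is negligible. Finally, $\beta_2$ is the antiderivative of the high frequency part of $-\Pi(\theta,n_\al)$, so $\|\beta_2\|_{W^{1,\infty}}\lesssim t^{\eta/10}\B^2$. Replacing $U$ by $g$ inside $\beta_2$ gains a factor $t^{-\eta}$, because very low inputs do not contribute. Replacing it in the remaining slot gains $t^{-\eta/2}$, because $\||D|^{1/2}(U-g)\|_{H^1}\lesssim\e_1t^{-\eta/2}$. This proves \eqref{eqg}.

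\emph{Step 2: linear and transport terms.} We have $\chi_t=-(\al/t)\chi_\al$. On the frequency band of $g$, the operator $[\chi,i\Lambda]+\chi_\al\Lambda'(D)$ has norm $\lesssim t^{-2+C\eta}$, by Taylor's formula. So the linear flow and $\chi_t$ contribute to $\mathcal M'$ the amount
\[
-\frac1{td}\Re\big\langle\chi_\al\,(\al+t\Lambda'(D))g,g\big\rangle+O(\e_0^2t^{-2+C\eta}).
\]
This is $O(\e_0^2t^{-2+C\eta})$, since $(\al+t\Lambda'(D))g=e^{it\Lambda}\al Pf$. As $\T_\sigma$ is skew-adjoint, the transport terms contribute
\[
-\frac1d\langle[\chi,\T_\sigma]g,g\rangle-\frac1d\int(\beta_1\chi)_\al|g|^2 .
\]
This is compatible with \eqref{Mprime}, because $\|\chi_\al\|_\infty\lesssim(td)^{-1}$.

\emph{Step 3: the cubic term.} We need two properties of $\mathcal C$.

First, its symbols are purely imaginary. Indeed, the reversibility of \eqref{arc} corresponds to the map $\mathcal RU(\al)=-\overline{U(-\al)}$. Each of the operators $F$, $\T_\sigma U$ and $\DD_{\beta_2}U$ anticommutes with $\mathcal R$, so $N_0$ commutes with it. Hence $\mathcal C(\mathcal RU)=-\mathcal R\mathcal C(U)$, which is the claim.

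Second, localize the inputs and the output to the band of $g$. Then the kernel of $\mathcal C$, weighted by $\langle y\rangle^{1/10}$, has mass $\lesssim t^{C\eta}$. To see this, note that $\mathcal C$ consists of the operator $\pa\K_2$ of Appendix \ref{DN} and of compositions of two bilinear operators. For $\K_2$ the weight is absorbed by the factor $(\la'r)^{-1}$ in \eqref{shell}. In the compositions, whenever a multiplier acts at a very low intermediate frequency $\nu$, it comes with a factor $\nu^{1/2}$ at least. This is the case for the quadratic part of $n$, for $F_2$ and for $N_0$, while $\beta_2$ has no such frequencies. This factor absorbs the loss $\nu^{-1/10}$.

By \eqref{wave}, for $\al\in\operatorname{supp}\chi$ and $|y|\le t^{1/10}$, the value $g(\al+y)$ differs from the plane wave $t^{-1/2}\Gamma e^{i\Psi+i\xi y}$ by at most $C\e_0t^{-3/5+\eta}$. Here $\Gamma,\Psi,\xi$ are evaluated at $\al$. The kernel bound lets us discard $|y|\ge t^{1/10}$. So, pointwise on the support of $\chi$,
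\[
P\mathcal C(g,g,g)\,\bar g=t^{-2}\sum_{j=0}^3c_j(\xi)\Gamma^j\bar\Gamma^{4-j}e^{i(2j-4)\Psi}+O(\e_0^4t^{-2-1/300}).
\]
The coefficients $c_j$ are purely imaginary, with $C^{1/10}$ norms $\lesssim t^{C\eta}$. The term $j=2$ has zero real part. For $j\ne2$ we mollify the amplitude at scale $t^{1/2}$ in $\al$ and integrate by parts, using $|\Psi_\al|\gtrsim t^{-100\delta}$. This gains $t^{-1/20+C\eta}$. Since the support of $\chi$ has length $\lesssim td$, we obtain \eqref{Mprime}.
\end{proof}

\subsection{Proof of Proposition \ref{boot}}
Let $\kappa=2\max(\la,\la^{-1})$ and $t_\la=\kappa^{1/(100\delta)}$. We claim that, for all $t\in[1,T]$,
\begin{equation}\label{Z}
\|\widehat{f_\la}\|_\infty+t^{1/2}\la^{-1/4}\|v_\la\|_\infty\lesssim\e_0\kappa^{1/100}\la^{-1/2}\langle\la\rangle^{-5/2}.
\end{equation}
For $t\le t_\la$ this follows from \eqref{Zweak}. For $t\ge t_\la$ we sum Lemma \ref{flux} over dyadic time intervals. The total change of $|\widehat f|^2$ is $\lesssim\e_0^2t_\la^{-\eta/300}\le\e_0^2\kappa^{-6}$. This bounds $\widehat{f_\la}$, and \eqref{stat} then bounds $v_\la$.

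Summing \eqref{Z} gives $|v|_{1/3,5/2}\lesssim\e_0t^{-1/2}$. Together with $\|v\|\lesssim\e_0$, it also gives $\|v\|_{H^2}\lesssim\e_0$. The same bounds hold for $U$. With Propositions \ref{high} and \ref{linearized}, this completes the proof.\qed

\subsection{Proof of Theorem \ref{main}}\label{end}
We may assume that $\delta$ is small. Shifting time by one changes $S_Eu$ by $\frac32u_t$, and $\|u_t\|\lesssim\|u\|_{H^2}$.

\emph{Comparison of norms.} The map $x\mapsto\al$ has derivative $\sqrt{1+h_x^2}$. By the usual composition estimates, $\|U\|_{H^s}\approx\|u\|_{H^s}$ for $s=2,5$, as long as the $H^2$ norms are small. Moreover
\[
S_E=S+\tau_E\pa_\al,\qquad\tau_E=\int_{-\infty}^x\sin\theta\;S_Eh_x\,dx' .
\]
Since $\|\tau_E\|_\infty+\|\pa\tau_E\|\lesssim\|u\|_{H^2}\|S_Eu\|$, we get $\|U\|+\|SU\|\approx\|u\|+\|S_Eu\|$.

\emph{Smooth data.} Let $\widehat{u_0}\in C_c^\infty(\mathbb R\setminus\{0\})$. The standard local theory \cite{ABZ} gives a solution in $H^\infty$, which can be continued while $\|h\|_{H^6}+\|\phi\|_{H^{11/2}}$ stays bounded. It also gives Lipschitz dependence on the data in weaker norms. Applied to the rescaled solutions, this shows that the solution is smooth in our sense. Under \eqref{BA}, $\|h\|$ and $\|\phi\|$ grow at most linearly. So Proposition \ref{boot} and a continuity argument give a global solution satisfying \eqref{concl1}. The bound \eqref{concl2} follows from \eqref{nb}, \eqref{KSv} and the identities
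\[
h_x=\tan\theta,\qquad\phi_x=\sigma\sec\theta,\qquad h_t=n\sec\theta .
\]

\emph{General data.} Let $U$ and $\widetilde U$ be two solutions on a bounded time interval, bounded in $H^5$ and small in $H^2$, and let $W=U-\widetilde U$. By Lemma \ref{map}(ii), the differences of $n$ and of $\sigma-\rho^\flat$ are $\lesssim\|W\|$ in $H^{-1/2}$. Hence the difference of $\beta$ is $\lesssim\|W\|$ in $L^\infty\cap\dot H^1$. Proposition \ref{para} and Lemma \ref{map}(i) then give $\LL W=O(\|W\|)$. The first step in the proof of Lemma \ref{lin} yields $\|W(t)\|\lesssim\|W(1)\|$, with a constant depending on the interval and on the $H^5$ bounds.

This proves uniqueness, since by continuity a second solution remains small in $H^2$ for a short time after any time at which it agrees with ours. The smooth data above are dense in the norm \eqref{data}. So the corresponding solutions converge locally uniformly in time in $H^s$, for all $s<5$. The limit solves \eqref{CW} and inherits \eqref{concl1} and \eqref{concl2}. It is continuous in $H^5$, because $\pa^5U$ solves the linear equation $\LL\pa^5U\in L^\infty_{\rm loc}L^2$.\qed

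\appendix

\section{The Dirichlet--Neumann operator}\label{DN}

We prove Proposition \ref{propDN}. The expansion of the Cauchy integral is in the spirit of \cite[Appendix B]{IP}, but it is organized in terms of differences of $\theta$.

\subsection{The Cauchy integral}
Let $q=\sigma-in$. Then $q\,d\al$ is the differential of the complex potential along the surface. Cauchy's formula gives
\begin{equation}\label{cauchy}
(H+\K)q=iq,\qquad\K q:=\frac1\pi\int\pa_\al L(\al,\al')\,q(\al')\,d\al',\qquad L:=\log\frac{z(\al)-z(\al')}{\al-\al'} .
\end{equation}
The real part is $n=H\sigma+\Re\K(\sigma-in)$. The $L^2$ norm of $\K$ is $\lesssim\|\theta\|_\infty$ \cite{CMM}, so this equation determines $n$ by a Neumann series.

Let $y=\al-\al'$, $\Delta(s)=\theta(\al-sy)-\theta(\al)$ and $X=\int_0^1e^{i\Delta(s)}ds$. Then
\[
L=i\theta(\al)+\log X,\qquad y\pa_\al L=\frac1X-1,\qquad y\pa_{\al'}L=1-\frac{e^{i\Delta(1)}}X,\qquad y^2\pa_\al\pa_{\al'}L=\frac{e^{i\Delta(1)}}{X^2}-1 .
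\]
Apart from $i\theta(\al)$, the part of degree $k$ of each expression is an average of products $\prod_{j\le k}\Delta(s_j)$, against a measure of mass at most $C^k$. For an input at frequency $\la_j$, the difference $\Delta(s_j)$ gains a factor $\min(1,\la_j|y|)$ in every $L^p$.

Let $\K_k$ be the part of $\K$ of degree $k$ in $\theta$. In particular $\K_1q=i\pa[\pa^{-1}\theta,H]q$.

\begin{lemma}\label{Kb}
Let the inputs $\theta$ have frequencies $\la_1\ge\dots\ge\la_k$, let $q$ have frequency $\la'$, and let $\mu=\min(\la_0,\la_k)$. Then $\K_kq=0$ unless $\la'\le8k\la_1$, and
\[
\|P_{\la_0}\K_k\|_{\vec\la}\le C^k\omega(\mu/\la'),\qquad\omega(x):=\begin{cases}x^{3/4},&x\le1,\\1+\log x,&x\ge1.\end{cases}
\]
For $k=1$ there is no logarithm.
\end{lemma}

\begin{proof}
The symbol of $\K_k$ is an average of alternating sums of $\mathrm{sgn}(\xi'+\sum_{j\in J}s_j\xi_j)$ over $J\subset\{1,\dots,k\}$. These sums vanish if $|\xi'|>\sum|\xi_j|$. For $k=1$, the explicit formula gives the bound $\la_0/\la_1$, with $\la_0,\la'\lesssim\la_1$.

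Let $k\ge2$. Write $\K q=\frac1\pi\pa_\al\int Lq$ and localize to dyadic shells $|y|\approx r$. We may keep $\pa_\al$ outside, at the cost $\la_0$, or put it on the kernel. Independently, we may integrate by parts once against $q$. By the four formulas above, each shell contributes at most
\begin{equation}\label{shell}
C^k\min(1,\la_0r)\,\min\big(1,(\la'r)^{-1}\big)\,\min(1,\la_kr).
\end{equation}
Summing over $r$ gives the result.
\end{proof}

\subsection{Proof of (i) and (iii)}
By Lemma \ref{Kb}, the operator $|D|^{-1/2}\K_k|D|^{1/2}$ has dyadic norm at most $C^k\Theta$, where $\Theta=(\la'/\la_0)^{1/2}\omega(\mu/\la')$. For every $\gamma'<1/2$,
\begin{equation}\label{Theta}
\Theta\lesssim\min\{(\la'/\la_0)^{\gamma'},(\la_0/\la')^{1/4}\},\qquad\Theta\lesssim(\mu/\la_0)^{1/2}.
\end{equation}
Let $\mathsf g(x)=\min(x^\gamma,x^{-1/5})$, with $0<\gamma<\gamma'$. We show by induction along the Neumann series that each term has norm at most $C^k\mathsf g(\la_*/\la_0)$.

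Suppose that the operator $|D|^{-1/2}\K_k|D|^{1/2}$ is applied to a term whose lowest input frequency is $\mu_1$. The first bound in \eqref{Theta} gives $\sum_{\la'}\Theta\,\mathsf g(\mu_1/\la')\lesssim\mathsf g(\mu_1/\la_0)$. This suffices if $\la_k\ge\mu_1$. It also suffices if $\la_0\le\la_k<\mu_1$, since $\mathsf g$ decreases on $[1,\infty)$. In the remaining case we use the second bound in \eqref{Theta} and $\sum_{\la'}\mathsf g(\mu_1/\la')\lesssim1$. There are at most $C^k$ terms of order $k$, so $|D|^{-1/2}n\in\fS$. If $\sigma$ dominates, the innermost factor $\K$ vanishes. This proves (i).

The identity \eqref{cauchy} holds in any parametrization, with the complex angle $\theta=-i\log z_\al$, and the estimates above hold for complex $\theta$. An infinitesimal reparametrization by $\tau$ changes $\theta$ by $\tau\theta_\al-i\tau_\al$, and $q$ by $\pa(\tau q)$. Thus (iii) holds, with $r$ the derivative of the series with respect to $\theta$ in the direction $-i\tau_\al$.

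\subsection{Proof of (ii)}
By \eqref{cauchy}, $G$ is the real part of
\[
\mathcal E:=\pa\K q-iT_{(H+\K)q}\theta_\al+i|D|T_q\theta .
\]
We regard $\mathcal E$ as a series in the independent inputs $\theta$ and $|D|^{-1/2}q$. This suffices, by (i) and the substitution property. By Lemma \ref{Kb}, $\pa^{-1}\mathcal E\in\fW^{1/2}$ and $\mathcal E\in\fW^{3/2}$, and $\mathcal E$ vanishes when $q$ dominates.

Suppose that an input $\theta_1$ dominates. We have $\pa_\al X=-i\theta_\al X+(1-e^{i\Delta(1)})/y$ at fixed $y$. Therefore
\[
\pa\K q=i\theta_\al(H+\K)q-i|D|(\theta q)+i\theta|D|q+\K q_\al+\mathcal Jq,
\]
where $\mathcal Jq$ consists of the terms of degree at least two in $\frac1\pi\int(e^{i\Delta(1)}-1)X^{-2}y^{-2}q(\al-y)\,dy$. In $\mathcal E$, the paraproducts cancel the terms where the derivative falls on $\theta_1$. We are left with $i\theta|D|q$, $\K q_\al$, $\mathcal Jq$, and $i\theta_\al\K q$ with $\theta_1$ inside $\K$. All of these except $\mathcal Jq$ satisfy the $\fG$ bound by Lemma \ref{Kb}, since $\mu\le\la_{(2)}$ whenever $\K_k$ has $k\ge2$.

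For $\mathcal J_k$ it is enough to prove the bound $C^k(\la_{(2)}\la_k)^{1/2}$, since $q$ carries a further factor $(\la')^{1/2}$. If $k\ge3$, this follows from
\[
\int y^{-2}\min(1,\la_2|y|)\min(1,\la_k|y|)\,dy\lesssim\la_k\log(2\la_2/\la_k).
\]
If $k=2$, the region $|y|\ge1/\la_{(2)}$ contributes $\la_2\log(2\la_{(2)}/\la_2)$. In the region $|y|\le1/\la_{(2)}$, we replace $\Delta_2(s_2)q(\al-y)$ by $-s_2y\,\theta_2'(\al)q(\al)$. The error has size $\la_2\la_{(2)}y^2$ and contributes $\la_2$. The main term is $\theta_2'q$ times a truncated Hilbert transform of $\theta_1$. Truncated Hilbert transforms are uniformly bounded on every $L^p$ for functions with dyadic frequency support, so this term also contributes $\la_2$.\qed

\end{document}
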